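\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\St}{\widetilde{\mathbb S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Free entropy and proper proximality of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finitely generated group whose von Neumann algebra has infinite $1$-bounded entropy is properly proximal. In particular, this holds whenever the group von Neumann algebra has a generating tuple of free entropy dimension greater than one. No soficity, exactness or finite presentation is assumed. We also show that every countable group measure equivalent to an inner amenable group has a strongly $1$-bounded von Neumann algebra. The proofs use microstates to place the group close to a coarse subalgebra of a matrix ultraproduct, and then study this position in the bidual of the Stone--\v{C}ech boundary.
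\end{abstract}

\maketitle

\section{Introduction and statements of main results}

This paper connects two ways of measuring how much a group von Neumann algebra resembles a free group factor. The first counts matrix approximations. It began with Voiculescu's free entropy dimension $\delta_0$ \cite{Vo96}, and led to Jung's strong $1$-boundedness \cite{Ju07} and Hayes's $1$-bounded entropy $h$ \cite{Ha18}. A diffuse tracial von Neumann algebra $M$ is strongly $1$-bounded exactly when $h(M)<\infty$, and then every finite generating tuple has $\delta_0\le 1$. The second is dynamical: it is the proper proximality of Boutonnet, Ioana and Peterson \cite{BIP21}, extended to von Neumann algebras in \cite{DKEP23}.

For a II$_1$ factor, both $h(M)=\infty$ and proper proximality rule out property Gamma. Proper proximality does not imply $h(M)=\infty$, as $\mathrm{SL}_3(\mathbb Z)$ shows \cite{Ju07,BIP21}. We are concerned with the other direction: does infinite entropy force proper proximality? A partial answer follows by combining two known results.

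\begin{thm}[Shlyakhtenko \cite{Sh21}, Ding \cite{Di22}]\label{known}
Let $G$ be an infinite countable group.
\begin{enumerate}
\item If $G$ is sofic and finitely presented, and $\beta_1^{(2)}(G)=0$, then $h(LG)<\infty$.
\item If $G$ is exact and $\beta_1^{(2)}(G)>0$, then $G$ is properly proximal.
\end{enumerate}
\end{thm}

Thus the answer is positive for groups that are at once sofic, exact and finitely presented. The proofs of (1) in \cite{Sh21,HJK21b} differentiate the relators and estimate a Fuglede--Kadison determinant. The recent work \cite{W26} on $\beta_1^{(2)}$ and W$^*$-equivalence also requires a finite presentation, or a finite set of relators that can stand in for one. Our first main result settles the problem for all finitely generated groups. Its proof uses neither relators nor $\ell^2$-Betti numbers.

\begin{thm}\label{main1}
Let $G$ be an infinite finitely generated group. If $h(LG)=\infty$, then $G$ is properly proximal. Equivalently, if $G$ is not properly proximal, then $LG$ is strongly $1$-bounded.
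\end{thm}

Free entropy does not directly distinguish Cartan subalgebras of a crossed product, because any algebra with a Cartan subalgebra is strongly $1$-bounded. Together with \cite[Theorems 1.4 and 1.5]{BIP21}, however, Theorem \ref{main1} turns entropy of $LG$ into rigidity of all its group measure space factors.

\begin{cor}
Let $G$ be an infinite finitely generated group, and suppose that $LG$ is generated by a finite self-adjoint tuple $x$ with $\delta_0(x)>1$. Then $G$ is properly proximal. For every free ergodic probability measure preserving action $G\curvearrowright X$, every weakly compact Cartan subalgebra of $L^\infty(X)\rtimes G$ is unitarily conjugate to $L^\infty(X)$. If $G$ is also weakly amenable, the same holds for every Cartan subalgebra.
\end{cor}

Inner amenable groups are not properly proximal \cite[Proposition 4.11]{BIP21}, and proper proximality is invariant under von Neumann equivalence \cite{IPR19}. This gives:

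\begin{cor}
If a finitely generated group $G$ is von Neumann equivalent to an inner amenable group, then $LG$ is strongly $1$-bounded.
\end{cor}

Our second main result removes finite generation under a stronger hypothesis. Recall that $G$ fails to be properly proximal exactly when a certain von Neumann algebra $\St(G)$ has a left invariant state (see Section \ref{sec:pp}).

\begin{thm}\label{main2}
Let $G$ be an infinite countable group. If $\St(G)$ has a normal left invariant state, then $LG$ is strongly $1$-bounded. This applies to every countable group that is measure equivalent to an inner amenable group.
\end{thm}

\begin{remark}
Strong $1$-boundedness of inner amenable groups is studied by Hayes and Kunnawalkam Elayavalli in \cite{HKE26}. Inner amenability is not a measure equivalence invariant \cite{DTW21}, so both of our theorems cover groups outside that class.
\end{remark}

We do not prove that $h(LG)\le 0$ in either theorem, and we leave the following open.

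\begin{question}
Does Theorem \ref{main1} hold for all countable groups? Is every II$_1$ factor with $h(M)=\infty$ properly proximal?
\end{question}

\section{Preliminaries}

Throughout, $G=\{g_1,g_2,\dots\}$ is an infinite countable group with a fixed enumeration, $u_g\in LG$ are the canonical unitaries, and $\omega$ is a free ultrafilter on $\mathbb N$. On a tracial von Neumann algebra, $\norm{\cdot}$ is the operator norm, $\norm{\cdot}_2$ is the norm given by the tracial state, and $\dist_2$ is the corresponding distance.

\subsection{The $1$-bounded entropy}
For $W\subset G$ finite and $\gamma>0$, let $\Omega_k(W,\gamma)$ be the set of maps $U:G\to\mathrm U(k)$ such that
\[
\norm{U_gU_h-U_{gh}}_2<\gamma,\qquad |\tr(U_g)-\tau(u_g)|<\gamma\qquad(g,h\in W).
\]
Put
\[
D(U,U')=\sup_j2^{-j}\norm{U_{g_j}-U'_{g_j}}_2,\qquad D^{\rm orb}(U,U')=\min_{v\in\mathrm U(k)}D(vUv^*,U').
\]
Let $K_\delta(E)$ be the least number of sets of $D^{\rm orb}$-diameter at most $\delta$ needed to cover $E$. Then
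\[
h(LG)=\sup_{\delta>0}h_\delta,\qquad\text{where}\quad h_\delta=\inf_{W,\gamma}\limsup_{k\to\infty}\frac1{k^2}\log K_\delta(\Omega_k(W,\gamma)).
\]
This is the orbital form of the definition (see \cite[Appendix A]{Ha18} and \cite[Section 2]{HJK21b}), written for the generators $u_g$. Indeed, microstates for unitaries are $\norm{\cdot}_2$-close to unitary microstates, and the weights $2^{-j}$ just let the finite set of generators grow as the scale shrinks.

We use the standard fact that the ball of radius $R$ in a real normed space of dimension $d$ has an $\eps$-net of at most $(1+2R/\eps)^d$ points. Only finitely many coordinates matter at a given scale, so $h_\delta<\infty$ for every $\delta$. If $G$ is amenable, then $h(LG)=0$ \cite{Ha18}.

\subsection{Proper proximality}\label{sec:pp}
Let $\partial G$ be the Stone--\v{C}ech boundary, so that $C(\partial G)=\ell^\infty(G)/c_0(G)$. The group acts on it on the left and on the right. Bounded functions on $G$ will be viewed as continuous functions on $\partial G$. Bounded Borel functions on $\partial G$ will be viewed as elements of $C(\partial G)^{**}$. Let $\St(G)$ be the von Neumann algebra of right invariant elements of $C(\partial G)^{**}$.

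\begin{thm}[{\cite[Theorem 4.3]{BIP21}}]\label{bidual}
The group $G$ is properly proximal if and only if $\St(G)$ has no left invariant state.
\end{thm}

Let $\mc A$ be the algebra of uniformly bounded sequences $f=(f_t)_{t\in\mathbb N}$ of Borel functions on $\partial G$ such that
\[
\lim_{t\to\omega}\ \sup_{p\in\partial G}|f_t(ph)-f_t(p)|=0\qquad(h\in G).
\]
The weak$^*$ limit of $f_t$ along $\omega$ belongs to $\St(G)$. Hence a left invariant state $\varphi$ on $\St(G)$ gives a left invariant state on $\mc A$, again denoted by $\varphi$, and $|\varphi(f)|\le\lim_\omega\norm{f_t}_\infty$. If $\varphi$ is normal, it extends to a normal state on $C(\partial G)^{**}$, that is, to a Radon probability measure $\mu$ on $\partial G$. In that case $\varphi(f)=\lim_\omega\int f_t\,d\mu$.

\subsection{Coarse subalgebras}\label{sec:coarse}

\begin{defn}
A von Neumann subalgebra $N$ of a tracial von Neumann algebra $Q$ is \emph{coarse} if the $N$-bimodule $H=L^2Q\ominus L^2N$ embeds in a multiple of $L^2N\otimes L^2N$. A \emph{coarse pair over $G$} is such an inclusion together with a trace preserving embedding $LG\subset Q$.
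\end{defn}

We do not require $N$ and $LG$ to contain one another. Given a coarse pair over $G$, write
\[
E=E_N,\qquad V=\mathrm{id}-E,\qquad a_g=E(u_g),\qquad d_g=V(u_g).
\]
Thus $\norm{a_g}\le1$, $\norm{d_g}\le2$ and $\norm{d_g}_2=\dist_2(u_g,N)$. From $d_{gx}=a_gd_x+V(d_gu_x)$ and its right-handed version we get
\begin{equation}\label{basic}
\norm{d_{gx}-a_gd_x}_2\le\norm{d_g}_2,\qquad\norm{d_{xg}-d_xa_g}_2\le\norm{d_g}_2.
\end{equation}
In particular, $g\mapsto\norm{d_g}_2$ is symmetric and subadditive.

Fix an embedding of $N$-bimodules
\[
H\subset H^0=(L^2N\otimes L^2N)^{\oplus I}\subset\widetilde H=(L^2Q\otimes L^2Q)^{\oplus I}.
\]
We write the $Q$-bimodule structure of $\widetilde H$ with dots, to distinguish it from multiplication in $Q$. Put $\sigma(g)\xi=u_g\cdot\xi\cdot u_g^*$. We need four facts.

\begin{enumerate}
\item[(C1)] For $\xi\in H$, the orthogonal projections onto $H^0$ of $u_g\cdot\xi$, $\xi\cdot u_g$ and $\sigma(g)\xi$ are $a_g\xi$, $\xi a_g$ and $a_g\xi a_g^*$.
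\item[(C2)] If $\xi\in H$ and $x,x'\to\infty$ in $G$, then $a_{x'}\xi a_x^*\to0$ weakly.
\item[(C3)] There is a unital positive map $\Theta:\ell^\infty(G)\to B(\widetilde H)$ whose range commutes with the right action, and such that $u_g^*\Theta(f)u_g=\Theta(f(g\,\cdot))$.
\item[(C4)] If a finite symmetric set $S\subset G$ generates a nonamenable subgroup, then $P\xi=|S|^{-1}\sum_{s\in S}a_s\xi a_s^*$ has norm at most $\kappa$ on $H$, where $\kappa<1$ depends only on $G$ and $S$.
\end{enumerate}

Facts (C1) and (C2) are checked on elementary tensors, using for (C2) that $a_x\to0$ weakly. For (C3), embed the left $LG$-module $L^2Q$ in a multiple of $\ell^2(G)$, compress the multiplication operators to $L^2Q$, and let them act on the first tensor leg. For (C4), Fell's absorption principle shows that $\sigma$ is contained in a multiple of the regular representation. Now apply (C1) and Kesten's criterion.

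\section{Proofs of main theorems}

\subsection{Proof of Theorem \ref{main1}}
The argument has two parts. First, infinite entropy produces coarse pairs in which the generators lie very close to $N$, but cannot be brought much closer by a unitary conjugation. Second, an invariant state on $\St(G)$ shows that they can always be brought much closer. For this we treat $g\mapsto d_ga_g^*$ as an approximate cocycle and take its weak limits on $\partial G$. By (C2), these limits are almost right invariant, so the state can be applied to them.

Finite generation enters only at the very end. Until then, $G$ is any infinite countable group.

We begin by constructing coarse subalgebras whose elements carry no entropy. The construction adapts Hayes's argument that the singular part of a bimodule does not increase entropy \cite[Theorem 3.8]{Ha18}. Here entropy is counted conditionally on fixed matrices; compare \cite[Section 6]{Je22}.

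Let $k_n\to\infty$ and $Q=\prod_\omega M_{k_n}(\mathbb C)$. View $L^2Q$ inside the Hilbert space ultraproduct $\mc H=\prod_\omega(M_{k_n}(\mathbb C),\norm{\cdot}_2)$. A \emph{list} is a sequence $F=(F_n)$ of nonempty finite sets $F_n\subset M_{k_n}(\mathbb C)$ that are uniformly bounded in $\norm{\cdot}_2$. Put
\[
\size(F)=\lim_{n\to\omega}k_n^{-2}\log|F_n|,\qquad [F]=\{(y_n)\in\mc H: y_n\in F_n\}.
\]

\begin{lem}\label{hull}
For every countable set $\mc C\subset Q$ there are a coarse subalgebra $N\subset Q$ containing $\mc C$ and a countable family $\mc F$ of lists, closed under finite unions, such that every $\xi\in N$ has the following property:
\begin{equation}\label{cheap}
\text{for all $\eps>0$ there is $F\in\mc F$ with $\size(F)<\eps$ and $\dist_2(\xi,[F])<\eps$.}
\end{equation}
\end{lem}

\begin{proof}
For $R\in\mathbb N$, let $\pi_R$ be the $\norm{\cdot}_2$-nearest point projection of $M_k(\mathbb C)$ onto its operator norm ball of radius $R$. It is $1$-Lipschitz, and it induces the nearest point projection of $\mc H$ onto the operator norm ball of radius $R$ in $Q$.

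Given a list $F$, integers $R,m\ge1$ and a rational $\eps\in(0,1)$, we define a list $F^{R,m,\eps}$. Write $k=k_n$, and consider all choices of $a_1,b_1,\dots,a_m,b_m\in\pi_RF_n$ with $\norm{\sum_ia_i\otimes b_i}_2\le\eps^2$. The operator $T(y)=\sum_ia_iyb_i$ on $(M_k(\mathbb C),\norm{\cdot}_2)$ satisfies
\[
\mathrm{Tr}(T^*T)=k^2\Big\lVert\sum_ia_i\otimes b_i\Big\rVert_2^2\le\eps^4k^2.
\]
So the spectral subspace $Z$ of $TT^*$ for $(\eps^2,\infty)$ has complex dimension at most $\eps^2k^2$. Moreover, $Ty$ is within $\eps$ of $Z$ whenever $\norm y_2\le1$. Choose an $\eps$-net of at most $(5/\eps)^{2\eps^2k^2}$ points in the $\norm{\cdot}_2$-ball of radius $2$ of $Z$. Let $F_n^{R,m,\eps}$ be the union of all these nets and $\{0\}$. Then
\begin{equation}\label{size}
\size(F^{R,m,\eps})\le2m\size(F)+2\eps^2\log(5/\eps).
\end{equation}

Start with one list of singletons representing each element of $\mc C\cup\{1\}$. Let $\mc F$ be the countable family generated from these by the operations
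\[
F\cup F',\quad F+F',\quad qF\ \ (q\in\mathbb Q+i\mathbb Q),\quad F^*,\quad\pi_RF,\quad(\pi_RF)(\pi_RF'),\quad F^{R,m,\eps}.
\]
Let $L$ be the set of $\xi\in L^2Q$ satisfying \eqref{cheap}. It is a closed $*$-invariant subspace, stable under each $\pi_R$. The set $N=L\cap Q$ is a unital $*$-algebra with $\norm{\cdot}_2$-closed unit ball, hence a von Neumann algebra. It contains $\mc C$. Since $\pi_R\xi\to\xi$ for $\xi\in L^2Q$, we have $L^2N=L$.

Decompose $L^2Q\ominus L^2N=H_c\oplus H_s$, where $H_c$ embeds in a multiple of $L^2N\otimes L^2N$ and $H_s$ is disjoint from that bimodule. Take $\xi\in H_s$ with $\norm\xi_2<1$, and a rational $\eps\in(0,1)$. By disjointness, the projection onto $H_s$ lies in the von Neumann algebra generated by $N\odot N^{\rm op}$ on $H_s\oplus(L^2N\otimes L^2N)$. So there are $a_1,b_1,\dots,a_m,b_m\in N$ with
\[
\Big\lVert\sum_ia_i\xi b_i-\xi\Big\rVert_2<\eps,\qquad\Big\lVert\sum_ia_i\otimes b_i\Big\rVert_2<\eps^2.
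\]
Choose $y\in Q$ with $\norm y_2<1$ and $\norm{\sum_ia_iyb_i-\xi}_2<\eps$. Let $R$ bound the norms of the $a_i$ and $b_i$. By \eqref{cheap}, there is $F\in\mc F$ with $\size(F)<\eps/m$ such that these elements can be replaced by $a_i',b_i'\in[\pi_RF]$ satisfying
\[
\Big\lVert\sum_ia_i'yb_i'-\xi\Big\rVert_2<\eps,\qquad\Big\lVert\sum_ia_i'\otimes b_i'\Big\rVert_2<\eps^2.
\]
In particular $\norm{\sum_ia_i'yb_i'}_2<2$, so $\sum_ia_i'yb_i'$ is within $2\eps$ of $[F^{R,m,\eps}]$. Therefore $\dist_2(\xi,[F^{R,m,\eps}])\le3\eps$. Letting $\eps\to0$ and using \eqref{size}, we get $\xi\in L=L^2N$. Thus $\xi=0$, and $N$ is coarse.
\end{proof}

The next proposition compares covering numbers at consecutive scales, as in \cite{Ju07,HJK21a,HJK21b}.

\begin{prop}\label{entropy}
Suppose that $h(LG)=\infty$. For every $t\in\mathbb N$ there are $\delta\in(0,1/t)$ and a coarse pair $N\subset Q$ over $G$ such that:
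\begin{enumerate}
\item $\norm{d_{g_j}}_2\le2^j\delta$ for all $j$;
\item $\norm{d_{g_j}}\le4\delta^{1/3}$ for $j\le t$;
\item $\sup_j2^{-j}\dist_2(vu_{g_j}v^*,N)\ge\delta/4$ for every unitary $v\in Q$.
\end{enumerate}
\end{prop}

\begin{proof}
Each $h_\delta$ is finite, and $\sum_i\sqrt{2^{-i}\delta}<\infty$. Since $\sup_\delta h_\delta=\infty$, there are arbitrarily small $\delta$ with $h_{\delta/2}>h_\delta+\sqrt\delta$. Choose such a $\delta<1/t$, so small that $\theta=\delta^{1/3}$ satisfies
\[
4^t\theta\le1,\qquad4t\delta\log(9/\theta)\le\sqrt\delta/2.
\]
Choose $W_n\uparrow G$, $\gamma_n\downarrow0$ and $k_n\ge n$ such that $\Omega_n=\Omega_{k_n}(W_n,\gamma_n)$ satisfies
\[
\log K_\delta(\Omega_n)\le(h_\delta+1/n)k_n^2,\qquad\log K_{\delta/2}(\Omega_n)\ge(h_{\delta/2}-1/n)k_n^2.
\]
Some $E_n\subset\Omega_n$ of $D^{\rm orb}$-diameter at most $\delta$ then has $\log K_{\delta/2}(E_n)\ge(\sqrt\delta-2/n)k_n^2$. Fix $Y_n\in E_n$. Replacing each element of $E_n$ by a conjugate, we may assume that $D(U,Y_n)\le\delta$ for all $U\in E_n$.

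We next obtain control in operator norm. Write $k=k_n$, and let $U\in E_n$ and $j\le t$. The matrix $U_{g_j}-Y_{n,g_j}$ has at most $(2^t\delta/\theta)^2k\le\delta k$ singular values larger than $\theta$. So it is within $\theta$, in operator norm, of a product $B_1B_2$, where $B_1$ is $k\times r$ with $\norm{B_1}\le2$, $B_2$ is $r\times k$ with $\norm{B_2}\le1$, and $r=\lfloor\delta k\rfloor$. Taking a $\theta/2$-net for $B_1$ and a $\theta/4$-net for $B_2$ gives a $\theta$-net of at most $(9/\theta)^{4\delta k^2}$ such products.

Partition $E_n$ according to the net points assigned to $j=1,\dots,t$. There are at most $\exp(\sqrt\delta k_n^2/2)$ pieces. Put $\alpha=\sqrt\delta/4$. After discarding finitely many $n$, we find a piece $E_n'$ and matrices $Z_{n,j}$ of norm at most $3$ with
\begin{equation}\label{large}
\log K_{\delta/2}(E_n')\ge\alpha k_n^2,\qquad\norm{U_{g_j}-Z_{n,j}}\le2\theta\quad(U\in E_n',\ j\le t).
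\end{equation}

Apply Lemma \ref{hull} to the elements $(Y_{n,g})_n$ and $(Z_{n,j})_n$ of $Q=\prod_\omega M_{k_n}(\mathbb C)$, obtaining $N$ and $\mc F$. Every choice of $U_n\in E_n'$ defines a trace preserving embedding $LG\subset Q$ by $u_g=(U_{n,g})_n$, and this embedding satisfies (1) and (2). It remains to make a choice that also gives (3).

Fix $m$ with $2^{-m}\le\delta/2$. For a list $F$, let $B_n(F)$ be the set of $U\in E_n'$ for which there are a unitary matrix $v$ and $z_1,\dots,z_m\in F_n$ with
\[
2^{-j}\norm{vU_{g_j}v^*-z_j}_2\le\delta/4\qquad(j\le m).
\]
Microstates with the same $z_1,\dots,z_m$ are at $D^{\rm orb}$-distance at most $\delta/2$. Hence $K_{\delta/2}(B_n(F))\le|F_n|^m$.

Enumerate the members of $\mc F$ of size less than $\alpha/(2m)$ as $F^1,F^2,\dots$, and put
\[
I_n=\{i\le n:m\log|F_n^i|\le\alpha k_n^2/2\}.
\]
For large $n$ we have $n\exp(\alpha k_n^2/2)<\exp(\alpha k_n^2)$. So by \eqref{large} we can choose $U_n\in E_n'$ outside $\bigcup_{i\in I_n}B_n(F^i)$.

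Suppose that (3) fails for some $v$. Lift $v$ to a sequence of unitary matrices. By \eqref{cheap} and closure under finite unions, there is $i$ such that $U_n\in B_n(F^i)$ for $\omega$-almost every $n$. But $i\in I_n$ for $\omega$-almost every $n$, a contradiction.
\end{proof}

We turn to the second part. Consider a sequence of coarse pairs $N_t\subset Q_t$ over $G$ and numbers $\delta_t>0$. We usually suppress $t$ in the notation of Section \ref{sec:coarse}. Put $\ell_t(x)=\norm{d_x}_2/\delta_t$, and assume that
\begin{equation}\label{bounded}
C_g:=\sup_t\ell_t(g)<\infty\qquad(g\in G).
\end{equation}
For fixed $t$, the function $\ell_t$ is bounded, so it defines a continuous function on $\partial G$. The following lemma is an asymptotic version of the construction of boundary maps from arrays in \cite[Section 3]{BIP21}.

\begin{lem}\label{cutoff}
Suppose that $G$ is nonamenable and that $\varphi$ is a left invariant state on $\St(G)$. Let $0<R_t\to\infty$, and put
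\[
\chi_t=\min\{1,\max\{2-\ell_t/R_t,0\}\}.
\]
Then $\chi=(\chi_t)$ belongs to $\mc A$, and $\varphi(\chi)=1$.
\end{lem}

\begin{proof}
Subadditivity gives
\begin{equation}\label{slow}
|\chi_t(gxh)-\chi_t(x)|\le(C_g+C_h)/R_t\qquad(g,x,h\in G),
\end{equation}
so $\chi\in\mc A$. Put $\xi_x=d_x/\norm{d_x}_2\in H$, with $\xi_x=0$ if $d_x=0$.

Fix $g$, suppose that $\ell_t(x)\ge R_t$, and let $r=\ell_t(g)/\ell_t(x)\le C_g/R_t$. For large $t$ we have $r\le1/2$. By \eqref{basic},
\[
\norm{\xi_{gx}-a_g\xi_x}\le2r,\qquad\norm{a_g\xi_x}\ge1-2r.
\]
By (C1), $\norm{u_g\cdot\xi_x-a_g\xi_x}^2=1-\norm{a_g\xi_x}^2\le4r$. The same argument applies on the right. Hence
\begin{equation}\label{direction}
\norm{\xi_{gx}-u_g\cdot\xi_x}\to0,\qquad\norm{\xi_{xg}-\xi_x\cdot u_g}\to0
\end{equation}
as $t\to\infty$, uniformly over the $x$ with $\ell_t(x)\ge R_t$.

For $f\in\ell^\infty(G)$ define
\[
\widetilde f_t(x)=(1-\chi_t(x))\ip{\Theta(f)\xi_x,\xi_x}.
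\]
By \eqref{slow}, \eqref{direction} and (C3), the sequence $\widetilde f$ belongs to $\mc A$, and $f\mapsto\varphi(\widetilde f)$ is a left invariant positive functional on $\ell^\infty(G)$. Since $G$ is nonamenable, this functional vanishes. Its value at $1$ is $1-\varphi(\chi)$.
\end{proof}

The rescaling in the next proof is in the spirit of Shalom's construction of cocycles \cite{Sha00}. We must pass to $\partial G$ before letting $t\to\omega$, because (C2) need not hold uniformly in $t$.

\begin{prop}\label{improve}
Suppose that $G$ is nonamenable and not properly proximal. In addition to \eqref{bounded}, assume that $\delta_t\to0$ and that $\norm{d_g}=O(\delta_t^{1/3})$ for each $g\in G$. Let $S\subset G$ be finite and let $\eps>0$. Then, for $\omega$-almost every $t$, there is a unitary $v\in Q_t$ with
\[
\dist_2(vu_sv^*,N_t)\le\eps\delta_t\qquad(s\in S).
\]
\end{prop}

\begin{proof}
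Enlarge $S$ so that it is symmetric and generates a nonamenable subgroup, and put $C=\max_{s\in S}C_s$. Let $\varphi$ be a left invariant state on $\St(G)$, given by Theorem \ref{bidual}.

\medskip\noindent\textbf{Step 1: an approximate cocycle.}
Put $c(g)=\delta_t^{-1}d_ga_g^*\in H\cap Q_t$, so that $\norm{c(g)}_2\le\ell_t(g)$. We claim that
\begin{equation}\label{cocycle}
\norm{c(gh)-c(g)-a_gc(h)a_g^*}_2\le5\min\{\norm{d_g}\ell_t(h),\ \ell_t(g)\norm{d_h}\}.
\end{equation}
Indeed, we have
\begin{gather*}
a_{gh}=a_ga_h+E(d_gd_h),\qquad d_{gh}=a_gd_h+d_ga_h+V(d_gd_h),\\
a_ha_h^*=1-E(d_hd_h^*).
\end{gather*}
Therefore $d_{gh}a_{gh}^*-d_ga_g^*-a_gd_ha_h^*a_g^*$ equals
\[
d_{gh}E(d_gd_h)^*+V(d_gd_h)a_h^*a_g^*-d_gE(d_hd_h^*)a_g^*.
\]
With $r=\min\{\norm{d_g}\norm{d_h}_2,\norm{d_g}_2\norm{d_h}\}$, these three terms have $\norm{\cdot}_2$-norm at most $2r$, $r$ and $2r$. This proves \eqref{cocycle}.

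\medskip\noindent\textbf{Step 2: an invariant mean.}
For $p\in\partial G$, let $b_t(p)\in H_t$ be the weak limit of $c(x)$ as $x\to p$. Then $\norm{b_t(p)}\le\ell_t(p)$. The map $b_t$ is weakly continuous and takes values in a separable subspace, so it is Borel for the norm topology.

Let the first variable in \eqref{cocycle} tend to $p$. By (C2),
\begin{equation}\label{right}
\norm{b_t(ph)-b_t(p)}\le5\norm{d_h}\ell_t(p).
\end{equation}
Define an affine isometry of $\widetilde H_t$ by $A_g\xi=c(g)+\sigma(g)\xi$. Let the second variable in \eqref{cocycle} tend to $p$, and use $\norm{\sigma(g)\xi-a_g\cdot\xi\cdot a_g^*}\le2\norm{d_g}\norm\xi$. This gives
\begin{equation}\label{left}
\norm{b_t(gp)-A_gb_t(p)}\le7\norm{d_g}\ell_t(p).
\end{equation}

Apply Lemma \ref{cutoff} with $R_t=\delta_t^{-1/6}$. Wherever $\chi_t(p)\ne0$, the right sides of \eqref{right} and \eqref{left} are $O(\delta_t^{1/6})$, uniformly in $p$. Let $\Psi=(\Psi_t)$ be any uniformly bounded, uniformly Lipschitz sequence of functions $\Psi_t:\widetilde H_t\to\mathbb C$. By \eqref{slow} and \eqref{right}, we may define
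\[
m(\Psi)=\varphi\big((\chi_t\cdot(\Psi_t\circ b_t))_t\big).
\]
The functional $m$ is linear and positive, $m(1)=1$, and $|m(\Psi)|\le\lim_\omega\norm{\Psi_t}_\infty$. By \eqref{slow} and \eqref{left},
\begin{equation}\label{invariant}
m(\Psi\circ A_g)=m(\Psi)\qquad(g\in G).
\end{equation}
Below, $\xi$ denotes the variable on which $m$ acts.

\medskip\noindent\textbf{Step 3: almost fixed vectors.}
Let $r_R$ be the radial retraction of $\widetilde H_t$ onto its ball of radius $R$. It is $1$-Lipschitz and commutes with $\sigma$, so
\begin{equation}\label{radial}
\norm{r_R(A_g\xi)-\sigma(g)r_R(\xi)}\le C_g.
\end{equation}
Define a positive functional on $\ell^\infty(G)$ by
\[
m_R(f)=R^{-2}m\big(\ip{\Theta(f)r_R(\xi),r_R(\xi)}\big).
\]
Its mass is $q_R=m(\min\{1,\norm\xi^2/R^2\})$, which decreases with $R$. By \eqref{invariant}, \eqref{radial} and (C3),
\[
|m_R(f(g\,\cdot))-m_R(f)|\le2C_g\norm f_\infty/R.
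\]
A weak$^*$ cluster point of $m_R$ as $R\to\infty$ is thus left invariant, and so is zero. Hence $q_R\to0$.

By the Riesz representation theorem, there is a vector $\beta=(\beta_t)$ in the Hilbert space ultraproduct $\prod_\omega\widetilde H_t$ such that
\[
\ip{\beta,\zeta}=m\big(\ip{r_R(\xi),\zeta_t}\big)\qquad\Big(\zeta=(\zeta_t)\in\prod\nolimits_\omega\widetilde H_t\Big).
\]
Since $b_t$ takes values in $H_t$, we may take $\beta_t\in H_t$.

Let $s\in S$ and $R>C$. The vector $r_R(A_s\xi)-\sigma(s)r_R(\xi)-c(s)$ vanishes when $\norm\xi\le R-C$, and always has norm at most $2C$. Its norm is therefore at most $2C\min\{1,\norm\xi^2/(R-C)^2\}$. By \eqref{invariant},
\[
\lim_{t\to\omega}\norm{\beta_t-\sigma(s)\beta_t-c(s)}\le2Cq_{R-C}.
\]
Given $\eps_0>0$, take $R$ large and project onto $H^0$. For $\omega$-almost every $t$ we obtain
\begin{equation}\label{almost}
\norm{c(s)+a_s\beta_ta_s^*-\beta_t}_2\le\eps_0\qquad(s\in S).
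\end{equation}

\medskip\noindent\textbf{Step 4: the unitary.}
We first replace $\beta_t$ by an element whose operator norm is controlled. Let $P$ and $\kappa$ be as in (C4), and put
\[
\bar c=|S|^{-1}\sum_{s\in S}c(s),\qquad\eta'=\sum_{i=0}^{n-1}P^i\bar c\in Q_t.
\]
Averaging \eqref{almost} gives $\norm{\bar c-(1-P)\beta_t}_2\le\eps_0$. Hence $\norm{\beta_t-\eta'}_2\le(\eps_0+C\kappa^n)/(1-\kappa)$. Choose $\eps_0$ and $n$, independently of $t$, so that
\[
\norm{c(s)+a_s\eta'a_s^*-\eta'}_2\le\eps/2\qquad(s\in S).
\]
We have $\norm{\eta'}_2\le nC$ and $\norm{\delta_t\eta'}\le n\max_{s\in S}\norm{d_s}=o(1)$.

Applying $V$ to $u_su_s^*=1$ gives $d_sa_s^*+a_sd_s^*=-V(d_sd_s^*)$. Thus $\norm{c(s)+c(s)^*}_2\le C\norm{d_s}=o(1)$. Let $y=\delta_t(\eta'-\eta'^*)/2$. This element is skew-adjoint, with $\norm y=o(1)$ and $\norm y_2=O(\delta_t)$. Taking skew-adjoint parts above yields
\[
\norm{d_sa_s^*+a_sya_s^*-y}_2\le(\eps/2+o(1))\delta_t.
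\]
Replacing $a_s$ by $u_s$ in this expression costs $o(\delta_t)$. Multiplying on the right by $u_s$, we get
\[
\norm{d_s-[y,u_s]}_2\le(\eps/2+o(1))\delta_t.
\]
Finally put $v=e^{-y}$. Taylor's formula gives
\[
\norm{vu_sv^*-u_s+[y,u_s]}_2\le2\norm y\norm y_2=o(\delta_t).
\]
Therefore $\norm{vu_sv^*-a_s}_2\le(\eps/2+o(1))\delta_t$ for all $s\in S$, as required.
\end{proof}

The two propositions together give the following criterion.

\begin{lem}\label{criterion}
Let $G$ be nonamenable and not properly proximal. Suppose that there are a finite set $S\subset G$ and $C>0$ such that every coarse pair over $G$ satisfies
\begin{equation}\label{control}
\sup_j2^{-j}\norm{d_{g_j}}_2\le C\max_{s\in S}\norm{d_s}_2.
\end{equation}
Then $h(LG)<\infty$.
\end{lem}

\begin{proof}
Otherwise, Proposition \ref{entropy} provides pairs $N_t\subset Q_t$ and numbers $\delta_t$ satisfying the hypotheses of Proposition \ref{improve}. Apply the latter with $\eps=1/(8C)$, obtaining some $t$ and $v\in Q_t$. The inclusion $N_t\subset Q_t$ with the embedding $u_g\mapsto vu_gv^*$ is again a coarse pair over $G$. So \eqref{control} gives
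\[
\sup_j2^{-j}\dist_2(vu_{g_j}v^*,N_t)\le\delta_t/8.
\]
This contradicts Proposition \ref{entropy}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose that $G$ is not properly proximal. We may assume that it is nonamenable. Let $S$ be a finite generating set, and enumerate $G$ in order of nondecreasing word length, so that $|g_j|_S\le j$. Subadditivity gives $\norm{d_{g_j}}_2\le j\max_{s\in S}\norm{d_s}_2$. Thus \eqref{control} holds with $C=1$, and Lemma \ref{criterion} applies.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
Without a finite generating set, we obtain \eqref{control} from normality of the state. The idea is a quantitative form of the upgrading argument of Ding and Kunnawalkam Elayavalli \cite[Lemma 3.3]{DKE21}. There, the right saturations of distinct cosets of an almost malnormal subgroup give orthogonal projections in the bidual. Here the subgroup is replaced by the set of group elements close to $N$, and malnormality is replaced by (C2).

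\begin{lem}\label{uniform}
Suppose that $G$ is nonamenable and that $\St(G)$ has a normal left invariant state. Then there are a finite set $S\subset G$ and $C>0$ such that every coarse pair over $G$ satisfies
\[
\sup_{g\in G}\norm{d_g}_2\le C\max_{s\in S}\norm{d_s}_2.
\]
\end{lem}

\begin{proof}
If not, then for each $t$ there are a coarse pair and $\gamma_t\in G$ with $\norm{d_{\gamma_t}}_2>t\max_{j\le t}\norm{d_{g_j}}_2$. Put $\delta_t=\norm{d_{\gamma_t}}_2/t$. Then $\ell_t(\gamma_t)=t$ and $\ell_t(g_j)\le1$ for $j\le t$, so \eqref{bounded} holds.

Let $\mu$ be a Radon probability measure on $\partial G$ representing the state. Lemma \ref{cutoff}, with $R_t=t/4$, gives $\lim_\omega\int\chi_t\,d\mu=1$. Hence, for some $t$, the open set
\[
X=\{p\in\partial G:\ell_t(p)<t/2\}
\]
has measure greater than $1/2$. Fix this $t$ and write $\gamma=\gamma_t$.

The indicator of the open set $XG$ lies in $\St(G)$, so $\mu(\gamma^{-1}XG)=\mu(XG)>1/2$. These two sets therefore meet. It follows that $\gamma p=p'h$ for some $p,p'\in X$ and $h\in G$.

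Let $x\to p$, and put $x'=\gamma xh^{-1}$, so that $x'\to p'$. Since $u_\gamma=u_{x'}u_hu_x^*$,
\[
\norm{d_\gamma-a_{x'}d_ha_x^*}_2\le\norm{u_\gamma-a_{x'}u_ha_x^*}_2\le\norm{d_{x'}}_2+\norm{d_x}_2.
\]
By (C2), $a_{x'}d_ha_x^*\to0$ weakly. Thus $\ell_t(\gamma)\le\ell_t(p')+\ell_t(p)<t$, a contradiction.
\end{proof}

Recall that a group is \emph{inner amenable} if it has a conjugation invariant mean vanishing on finite sets.

\begin{lem}\label{ME}
If $G$ is measure equivalent to an inner amenable group $\Lambda$, then $\St(G)$ has a normal left invariant state.
\end{lem}

\begin{proof}
Let $(\Sigma,m)$ be a measure equivalence coupling, with $G$ acting on the left and $\Lambda$ on the right. Write
\[
\Sigma=\bigsqcup_{\lambda\in\Lambda}X\lambda=\bigsqcup_{g\in G}gY,\qquad m(X)=1,\quad m(Y)<\infty.
\]
Define $\pi:\Sigma\to G$ by $z\in\pi(z)Y$, so that $\pi(gz)=g\pi(z)$. Let $\nu$ be a conjugation invariant mean on $\Lambda$ vanishing on finite sets.

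For measurable $B\subset X$ and $G$-invariant measurable $A\subset\Sigma$, put
\[
\mu_{B,A}(f)=\int_\Lambda\int_B1_A(x\lambda)f(\pi(x\lambda))\,dm(x)\,d\nu(\lambda)\qquad(f\in\ell^\infty(G)).
\]
This positive functional vanishes on $c_0(G)$, because $\sum_\lambda m(X\lambda\cap gY)=m(Y)<\infty$ for each $g$. So it is a Radon measure on $\partial G$, and $\mu=\mu_{X,\Sigma}$ is a probability measure.

The map $(B,A)\mapsto\mu_{B,A}$ is countably additive in norm in each variable. For $B$, this follows from $\norm{\mu_{B,A}}\le m(B)$. For $A$, note that each $Y\lambda$ is a fundamental domain for $G$, so $m(Y\cap A\lambda^{-1})=m(Y\cap A)$. For every finite $T\subset G$ we therefore have
\[
m(X\cap A\lambda^{-1})\le m(X\setminus TY)+|T|\,m(Y\cap A),
\]
uniformly in $\lambda$. Hence $\norm{\mu_{B,A}}\to0$ as $m(Y\cap A)\to0$.

Fix $g\in G$. For $\alpha\in\Lambda$ and $h\in G$, set
\begin{gather*}
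X_\alpha=\{x\in X:gx\in X\alpha\},\qquad X_\alpha'=gX_\alpha\alpha^{-1},\\
A_{\alpha,h}=\{z\in\Sigma:\pi(z\alpha)=\pi(z)h\}.
\end{gather*}
Both $(X_\alpha)_\alpha$ and $(X'_\alpha)_\alpha$ partition $X$. For fixed $\alpha$, the sets $A_{\alpha,h}$ are $G$-invariant and partition $\Sigma$.

If $x\in X_\alpha$ and $x'=gx\alpha^{-1}$, then $g\pi(x\lambda)=\pi(x'\lambda'\alpha)$, where $\lambda'=\alpha\lambda\alpha^{-1}$. The substitution $(x,\lambda)\mapsto(x',\lambda')$ preserves $m$ and $\nu$. With $\mu_{\alpha,h}=\mu_{X'_\alpha,A_{\alpha,h}}$, we obtain
\[
\mu(f(g\,\cdot))=\sum_{\alpha,h}\mu_{\alpha,h}(f(\cdot\,h)),\qquad\mu=\sum_{\alpha,h}\mu_{\alpha,h}.
\]
Both series of functionals converge in norm, so these identities extend to $f\in C(\partial G)^{**}$. For right invariant $f$ they give $\mu(f(g\,\cdot))=\mu(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We may assume that $G$ is nonamenable. By Theorem \ref{bidual} it is not properly proximal, and Lemma \ref{uniform} gives \eqref{control}. Hence $h(LG)<\infty$ by Lemma \ref{criterion}. The last assertion follows from Lemma \ref{ME}.
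\end{proof}

\end{document}
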